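\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Fl}{\mathbb F_\ell}
\newcommand{\Zl}{\mathbb Z_\ell}
\newcommand{\m}{\mathfrak m}
\newcommand{\gr}{\mathrm{gr}}
\newcommand{\cV}{\mathcal V}
\newcommand{\cL}{\mathcal L}
\newcommand{\cC}{\mathcal C}

\begin{document}
\title{\bf A pro-$\ell$ freeness theorem for the Galois group of multiple polylogarithms}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\tableofcontents

\section{Introduction}

{\bf 1.} We study the Galois group cut out by the $\ell$-adic multiple
polylogarithms with arguments in a field $F$, over the field cut out by the
logarithms. We prove that its finitely generated closed subgroups are free
pro-$\ell$ groups. This holds for every infinite field of positive
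characteristic different from $\ell$, and for fields closed under $N$-th roots
for a single $N>1$ prime to $\ell$. It is a local, integral form of Goncharov's
freeness conjecture, with no restriction on the weight, the depth or the
transcendence degree.

{\bf 2. The group $P(F)$}. Let $\ell$ be a prime and $F$ an infinite field of
characteristic different from $\ell$, with separable closure $F^s$. Let
$F_\infty$ be the field generated by all $\ell$-power roots of all elements of
$F$, and put $H:=\mathrm{Gal}(F^s/F_\infty)$.

For a finite set $S\subset F$ let $\pi_S$ be the pro-$\ell$ fundamental group of
$\mathbb A^1_{F^s}\setminus S$, with the standard tangential base point at
$\infty$. The group $H$ acts on it. Set
$$
P(F):=\mathrm{Im}\Bigl(H\longrightarrow\prod_S\mathrm{Aut}\,\pi_S\Bigr).
$$
These actions were studied by Anderson and Ihara [AI]. Their coefficients give
the $\ell$-adic multiple polylogarithms of Wojtkowiak [W]. The coefficients of
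weight one are Kummer characters, and they vanish on $H$.

{\bf 3. The freeness conjecture}. In [G3] Goncharov derives his conjectural
formula for $L(E,n)$ from the conjecture that the polylogarithmic complexes
$\Gamma(F,n)$ compute the rational $K$-theory of any field. In terms of the
motivic Lie algebra of $F$ this conjecture has two parts ([G1], [G2]): the ideal
of elements of weight at least two is free, and its generators are dual to the
classical polylogarithms. The group $P(F)$ is the pro-$\ell$ counterpart of that
ideal, so one expects it to be free. A parallel conjecture of Bogomolov [Bo] and
Positselski [Po] says that the maximal pro-$\ell$ quotient of $H$ is free when
$\mu_\ell\subset F$.

Charlton, Gangl, Radchenko and Rudenko [CGRR] proved the rational freeness
statement for multiple polylogarithms over a quadratically closed field,
assuming the depth one case of Goncharov's depth conjecture. The results below
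assume no conjecture.

{\bf 4. The results}. Consider the following condition.

\smallskip
$(*)$ {\it Either $F$ has positive characteristic, or there is an integer $N>1$
prime to $\ell$ such that $t^N-a$ splits over $F$ for every $a\in F$.}

\begin{theorem}\label{main}
Suppose that $F$ satisfies $(*)$. Then every finitely generated closed subgroup
of $P(F)$ is a free pro-$\ell$ group.
\end{theorem}

So two elements of $P(F)$ either lie in a procyclic subgroup or satisfy no
pro-$\ell$ relation at all. We obtain this from a more precise statement. In
chapter 2 we define a filtration $P(F)=P_1\supset P_2\supset\dots$ by closed
normal subgroups with
$$
[P_i,P_j]\subset P_{i+j},\qquad P_i^\ell\subset P_{\ell i},\qquad \bigcap_kP_k=1 .
$$
Thus $\mathfrak p:=\bigoplus_k P_k/P_{k+1}$ is a graded restricted Lie algebra
over $\Fl$.

\begin{theorem}\label{graded}
Suppose that $F$ satisfies $(*)$.

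a) The restricted Lie algebra $\mathfrak p$, considered without topology, is free.

b) Let $Q\subset P(F)$ be a closed subgroup such that all the groups
$Q/(Q\cap P_k)$ are finite. Then $Q$ is a free pro-$\ell$ group.
\end{theorem}

{\bf Remark}. These theorems fall short of the full conjecture in two ways. I do
not prove that $P(F)$ itself is free: the groups $P_k/P_{k+1}$ are in general
infinite, and the argument does not exclude relations that are infinite
convergent sums. Nor do I identify the generators with classical polylogarithms.
In particular the conjecture of [G3] on $L(E,n)$ does not follow.

Pstr\k{a}gowski [Ps] has recently described all finitely generated maximal
pro-$\ell$ Galois groups of fields containing $\mu_\ell$. His theorem applies to
the finitely generated closed subgroups of the maximal pro-$\ell$ quotient of
$H$. Whenever that quotient coincides with $P(F)$, it should give another
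approach to theorem \ref{main}. We do not use it.

{\bf 5. An explicit description of $\mathfrak p$}. Let $K:=\Fl((T))$, with
algebraic closure $\bar K$. Let $\cC$ be the $\bar K$-vector space with basis the
words in the letters $y_{a,n}$, where $a\in F^*$ and $n\geq1$. The letter
$y_{a,n}$ has degree $n$. Give $\cC$ the deconcatenation coproduct and the
quasi-shuffle product
\begin{equation}\label{qsh}
y_{a,i}u*y_{b,j}v=y_{a,i}(u*y_{b,j}v)+y_{b,j}(y_{a,i}u*v)-y_{ab,i+j}(u*v),
\end{equation}
whose unit is the empty word. Then $\cC$ is a connected graded commutative Hopf
algebra. (This is [Ho] after replacing each letter by its negative.) Its graded
dual $\cC^\vee$ is an algebra with the product
$(\varphi\psi)(w)=\sum_{w=w'w''}\psi(w')\varphi(w'')$.

\begin{theorem}\label{embed}
There is an injective homomorphism of graded restricted Lie algebras
$\mathfrak p\to\cC^\vee$, $\sigma\mapsto\varphi_\sigma$, with the following
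properties.

a) $\varphi_\sigma(w_1*w_2)=0$ for all nonempty words $w_1,w_2$.

b) If $F$ satisfies $(*)$, then $\mathfrak p\otimes_{\Fl}\bar K\to\cC^\vee$ is
injective.
\end{theorem}

The coefficients $\varphi_\sigma(w)$ are Galois analogues of the generating
series, in the index $n_0$, of the functions $Li_{n_0;n_1,\dots,n_r}$. The fact
that deconcatenation is the main part of their coproduct comes from Rudenko's
work [R]. Part b) was suggested by [CGRR], where the distribution relations are
used to separate weights. The use of multiplicative convolution to prove
quasi-shuffle relations is due to Deligne and Terasoma [DT]; see also [M], and
[GL] for the Mellin transform of sheaves.

{\bf 6. The structure of the paper}. In chapter 2 we construct the filtration
and the map $\sigma\mapsto\varphi_\sigma$. In chapter 3 we prove theorem
\ref{embed}a). These two chapters do not use $(*)$. In chapter 4 we prove
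theorem \ref{embed}b) and deduce theorems \ref{graded} and \ref{main}.

\section{A filtration on the Galois group}

{\bf 1. The action on $\pi_S$}. Fix a compatible system of primitive roots of
unity $\zeta_{\ell^n}$. Let $\mathfrak P$ be the union of the fields
$E((t^{-1/\ell^n}))$, where $E\subset F^s$ is finite over $F$. The group $H$ acts
on $\mathfrak P$ through the coefficients. This action commutes with the
automorphism
$$
x_\infty:\ t^{-1/\ell^n}\longmapsto\zeta_{\ell^n}t^{-1/\ell^n}.
$$
The field $\mathfrak P$ contains the maximal pro-$\ell$ extension $M_S$ of
$F^s(t)$ unramified outside $S\cup\{\infty\}$. By definition
$\pi_S=\mathrm{Gal}(M_S/F^s(t))$, and $H$ acts on it by conjugation.

For $a\in S$ choose a place $w$ of $M_S$ over $a$. Let $x_a$ be the generator of
its inertia group which multiplies $(t-a)^{1/\ell^n}$ by $\zeta_{\ell^n}$. The
group $\pi_S$ is free pro-$\ell$ on the $x_a$. In its abelianization
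$x_\infty\prod x_a=1$, so any one of the $x_a$ may be replaced by $x_\infty$ in
this basis.

Let $\sigma\in H$. Write $\sigma w=f_aw$ with $f_a\in\pi_S$. For $b\neq a$ the
element $(t-b)^{1/\ell^n}\in F((t^{-1/\ell^n}))$ is fixed by $\sigma$, and its
value at $w$ lies in $F_\infty^*$. So it has the same value at $w$ and at
$\sigma w$, and $f_a$ fixes it. Multiplying $f_a$ on the right by a power of
$x_a$, we get
\begin{equation}\label{fa}
\sigma w=f_aw,\qquad \sigma(x_a)=f_ax_af_a^{-1},\qquad f_a\in[\pi_S,\pi_S].
\end{equation}

An affine substitution $t\mapsto ct+d$ over $F$ extends to $\mathfrak P$ once the
roots $c^{1/\ell^n}\in F_\infty$ are chosen. The extension commutes with $H$ and
with $x_\infty$. So the constructions below are compatible with such
substitutions. They are also compatible with the projections
$\pi_{S'}\to\pi_S$ for $S\subset S'$.

{\bf 2. The filtration}. Let $A:=\Fl[[\pi_S]]$, with augmentation ideal $\m$. Put
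$$
X_a:=x_a-1,\qquad T:=x_\infty-1,\qquad \Lambda:=\Fl[[T]]\subset A .
$$
The algebra $\gr A=\bigoplus\m^i/\m^{i+1}$ is free on the $X_a$, $a\in S$.

For $b\in S$, the ring $A$ consists of the noncommutative power series in $T$ and
the $X_a$ with $a\neq b$. Let $J_b$ be the kernel of the retraction
$A\to\Lambda$ which kills these $X_a$. The retraction is given by the Kummer
character of $t-b$, so $J_b$ is stable under $H$. The ideal $\m^kJ_b$ has a
topological basis consisting of the monomials
\begin{equation}\label{basis}
uX_aT^j,\qquad a\neq b,\quad j\geq0,\quad u\mbox{ a monomial of length}\geq k .
\end{equation}

\begin{definition}
$H_k$ is the group of all $\sigma\in H$ such that
$(\sigma-1)J_b\subset\m^kJ_b$ for all $S$ and all $b\in S$. Its image in $P(F)$
is denoted by $P_k$.
\end{definition}

By translation invariance it is enough to check the condition for $b=0$.
Formula (\ref{fa}) gives
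\begin{equation}\label{diff}
\sigma X_a-X_a=(f_a-1)X_af_a^{-1}+X_a(f_a^{-1}-1),
\qquad f_a^{\pm1}-1\in J_b .
\end{equation}
Hence $H_1=H$. The next lemma is the reason for letting $b$ vary.

\begin{lemma}\label{drop}
If $\sigma\in H_k$, then $f_a\in1+\m^{k+1}$ for all $S$ and $a\in S$. In
particular $\sigma$ acts trivially on $A/\m^{k+2}$.
\end{lemma}

{\bf Proof}. Suppose that $f_a-1$ has a nonzero leading term $u\in\gr^dA$ with
$d\leq k$. The term of degree $d+1$ in $\sigma X_a-X_a$ is $uX_a-X_au$. For
$b\neq a$ we have $\sigma X_a-X_a\in\m^dJ_b$, and the image of $J_b$ in
$\m/\m^2$ is spanned by the $X_c$ with $c\neq b$. So no monomial of $uX_a-X_au$
ends in $X_b$. Therefore all monomials of $u$ end in $X_a$.

Since $f_a$ is group-like, $u$ is primitive for the coproduct $\Delta$ of
$\gr A$ in which all $X_c$ are primitive. Suppose that $u$ contains a monomial
$vX_bX_a^i$ with $b\neq a$, and choose one with $i\geq1$ minimal. Every other
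shuffle of $vX_b$ with $X_a^i$ ends in $X_bX_a^{i'}$ with $i'<i$. So the
coefficient of our monomial equals that of $vX_b\otimes X_a^i$ in $\Delta u$,
which is zero.

Thus $u$ is a multiple of $X_a^d$. But $f_a$ maps to $1$ in the commutative
quotient $\Fl[[X_a]]$ of $A$. Hence $u=0$, a contradiction. \hfill$\Box$

It follows that $\bigcap P_k=1$.

{\bf 3. The operators $D_\sigma$}. From now on $0\in S$ and $J:=J_0$. We write
$g\mapsto\bar g$ for the corresponding retraction $A\to\Lambda$. By
(\ref{basis}),
$$
\gr J:=\bigoplus_i\m^iJ/\m^{i+1}J=\gr A\otimes_{\Fl}J/\m J,\qquad
J/\m J=\bigoplus_{a\in S\setminus0}X_a\Lambda .
$$
Let $\sigma\in H_k$. It fixes $\Lambda$ pointwise, and
$(\sigma-1)\m^i\subset\m^{i+k+1}$ by lemma \ref{drop}. Therefore $\sigma-1$
induces an endomorphism $D_\sigma$ of $\gr J$ of degree $k$, which is left
$\gr A$-linear and right $\Lambda$-linear.

The map $\sigma\mapsto D_\sigma$ is additive on $H_k$, and $D_\sigma$ vanishes for
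all $S$ exactly when $\sigma\in H_{k+1}$. If $\tau\in H_j$, the commutator of
$\sigma$ and $\tau$ lies in $H_{j+k}$ and its operator is $[D_\sigma,D_\tau]$.
Since $\sigma^\ell-1=(\sigma-1)^\ell$, the element $\sigma^\ell$ lies in
$H_{\ell k}$ and its operator is $D_\sigma^\ell$. So $P(F)$ is a pro-$\ell$ group,
and $\mathfrak p$ embeds as a restricted Lie algebra in
$\prod_S\mathrm{End}(\gr J)$.

By lemma \ref{drop} the first term in (\ref{diff}) lies in $\m^{k+1}J$. So the
second lies in $\m^kJ$, and (\ref{basis}) shows that $f_a^{-1}-1\in\m^{k-1}J$.
Consequently
\begin{equation}\label{start}
D_\sigma(X_a)\in X_a\cdot\gr^{k-1}J .
\end{equation}

{\bf 4. The coefficients $\varphi_\sigma$}. We need generators of the lines
$X_a\Lambda$ which behave well under homotheties. Let $\tilde F$ be the group of
compatible systems $\tilde a=(a^{1/\ell^n})$ with $a\in F^*$. It is an extension
of $F^*$ by $\Zl(1)$. A place $w$ over $a$ determines such a system, namely the
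values of the functions $t^{1/\ell^n}$.

One has $gX_ag^{-1}\equiv X_a\bar g^{-1}$ modulo $\m J$ for $g\in\pi_S$. So the
class of $X_a$ in $J/\m J$ depends only on $\tilde a$. Call it $X_{\tilde a}$.
The same formula shows that $X_{\eta\tilde a}=X_{\tilde a}\,\chi(\eta)$ for
$\eta\in\Zl(1)$, where $\chi:\Zl(1)\to\Lambda^*$ is a character independent of
$a$. Since $\bar K^*$ is divisible, $\chi$ extends to a homomorphism
$\tilde F\to\bar K^*$. Fix an extension and put
$$
e_a:=X_{\tilde a}\,\chi(\tilde a)^{-1}\in(J/\m J)\otimes_\Lambda\bar K .
$$
This depends only on $a$. The homothety given by $\tilde c$ sends $e_a$ to
$\chi(\tilde c)e_{ca}$.

By (\ref{start}) there is a unique expansion
\begin{equation}\label{expand}
D_\sigma e_{z_0}=\sum\varphi_\sigma(y_{a_1,n_1}\cdots y_{a_r,n_r})\,
X_{z_0}X_0^{n_1-1}\cdots X_{z_{r-1}}X_0^{n_r-1}\otimes e_{z_r}.
\end{equation}
The sum is over $n_1+\dots+n_r=k$ and $z_1,\dots,z_r\in S\setminus0$, and
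$a_i:=z_i/z_{i-1}$. The coefficients do not change when $S$ is enlarged, or when
all $z_i$ are multiplied by the same $c\in F^*$. So they depend only on the word,
as the notation indicates, and they define $\varphi_\sigma\in\cC^\vee$ of degree
$k$.

By left linearity the operator $D_\sigma D_\tau$ has coefficients
$\varphi_\sigma\varphi_\tau$. We have obtained the injective homomorphism
$\mathfrak p\to\cC^\vee$ of theorem \ref{embed}.

\section{Multiplicative convolution and the quasi-shuffle relations}

In this chapter we fix $\sigma\in H_k$. Varieties and sheaves are defined over
the fixed field of $\sigma$ in $F^s$. Cohomology is always taken over $F^s$, so
that $\sigma$ acts on it.

{\bf 1. Admissible sheaves}. Let $X=\mathbb A^1\setminus S$, with
$0\in S\subset F$. Consider a lisse $\Fl$-sheaf $\cV$ on $X$ with a filtration
$$
0=\cV_{-1}\subset\cV_0\subset\dots\subset\cV_k=\cV
$$
whose graded pieces are geometrically constant. Its stalk $V$ at the base point
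is an $A$-module with a compatible action of $\sigma$, and $\m^{k+1}V=0$. We call
$\cV$ {\it admissible} if $\sigma$ acts trivially on $V$.

\begin{lemma}\label{point}
Let $b\in X(F)$. Then $\cV$ is admissible if and only if $\sigma$ acts trivially
on the stalk of $\cV$ at $b$.
\end{lemma}

{\bf Proof}. Add $b$ to $S$. By (\ref{fa}) the automorphism $f_b^{-1}\sigma$ fixes
a place over $b$. So its action on $V$ is isomorphic to the action of $\sigma$ on
the stalk at $b$. By lemma \ref{drop}, $f_b$ acts trivially on $V$. \hfill$\Box$

{\bf 2. The Mellin transform}. Let $\cL$ be the lisse $\Lambda$-sheaf of rank one
on $\mathbb G_m$ on whose stalk $g\in\pi_S$ acts by $\bar g^{-1}$ and $\sigma$
acts trivially. It is associated with the torsor of $\ell$-power roots of $t$.
Hence its pull-back under multiplication is $\cL\boxtimes\cL$.

Cohomology with coefficients in $\cV\otimes\cL$ means the limit of the cohomology
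groups modulo $T^n$, tensored over $\Lambda$ with $\bar K$. The usual formalism
of $\ell$-adic sheaves applies, with $\Lambda$ in place of $\Zl$.

Since $V$ is unipotent, $x_\infty-1$ is invertible on the stalk $V\otimes\bar K$
of $\cV\otimes\cL$. So $H^0(X,\cV\otimes\cL)=0$, and every class in
$H^1(X,\cV\otimes\cL)$ is represented by a unique cocycle on $\pi_S$ vanishing at
$x_\infty$. The values of this cocycle at the $x_a$, $a\neq0$, are arbitrary.

On the other hand, consider the continuous maps $\Phi:J\to V\otimes\bar K$ which
are left $A$-linear and right $\Lambda$-linear. By (\ref{basis}) they are given by
arbitrary values $\Phi(X_a)$, $a\neq 0$. The identity
$$
gh\bar h^{-1}\bar g^{-1}-1=g(h\bar h^{-1}-1)\bar g^{-1}+(g\bar g^{-1}-1)
$$
shows that $g\mapsto\Phi(g\bar g^{-1}-1)$ is a cocycle. It vanishes at $x_\infty$
and takes the value $\Phi(X_a)$ at $x_a$. We therefore identify
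$H^1(X,\cV\otimes\cL)$ with the space of such maps $\Phi$. The identification
commutes with $\sigma$.

\begin{lemma}\label{mellin}
Let $\cV$ be admissible.

a) If $\cV=\cV_{k-1}$, then $\sigma$ acts trivially on $H^1(X,\cV\otimes\cL)$.

b) Let $\Phi\in H^1(X,\cV\otimes\cL)$ be fixed by $\sigma$, and let
$\bar\Phi:J/\m J\to\gr_kV\otimes\bar K$ be the induced map. Then for every
$z_0\in S\setminus0$ one has in $V_0\otimes\bar K$, with the notation of
(\ref{expand}),
\begin{equation}\label{inv}
\sum\varphi_\sigma(y_{a_1,n_1}\cdots y_{a_r,n_r})\,
X_{z_0}X_0^{n_1-1}\cdots X_{z_{r-1}}X_0^{n_r-1}\,\bar\Phi(e_{z_r})=0 .
\end{equation}
\end{lemma}

{\bf Proof}. The class $\Phi$ is fixed by $\sigma$ exactly when it kills
$(\sigma-1)J$. In case a) it kills all of $\m^kJ$. In general it kills
$\m^{k+1}J$, so $\Phi\circ(\sigma-1)=\Phi\circ D_\sigma$. Now apply
(\ref{expand}). \hfill$\Box$

{\bf 3. The sheaves attached to two words}. We begin the proof of theorem
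\ref{embed}a). Let $w_1,w_2$ be nonempty words of degrees $k_1,k_2$. We may
assume $k_1+k_2=k$.

Write $w_1=y_{a_1,n_1}\cdots y_{a_r,n_r}$ and put
$$
p_0:=1,\quad p_i:=a_1\cdots a_i,\quad S_1:=\{0,p_0,\dots,p_r\},\quad
\mu_1:=X_{p_0}X_0^{n_1-1}\cdots X_{p_{r-1}}X_0^{n_r-1}.
$$
The $p_i$ need not be distinct. Define a $\pi_{S_1}$-module $V'$ with basis
$v'_0,\dots,v'_{k_1}$ as follows: $X_pv'_i=v'_{i-1}$ if the $i$-th letter of
$\mu_1$ from the left is $X_p$, and $X_pv'_i=0$ otherwise. Then
$\mu_1v'_{k_1}=v'_0$, and every other monomial of length $k_1$ kills $v'_{k_1}$.
By lemma \ref{drop} we may let $\sigma$ act trivially on $V'$. We get an
admissible sheaf $\cV'$ on $U_1:=\mathbb A^1\setminus S_1$.

In the same way $w_2$ gives points $q_0=1,\dots,q_s$, a set $S_2$, a monomial
$\mu_2$, a module $V''$ with basis $v''_j$, and a sheaf $\cV''$ on $U_2$. For this
second factor we write $Y_q$ instead of $X_q$. Below, $p$ and $q$ run over the
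nonzero elements of $S_1$ and $S_2$.

Let $\cV:=\cV'\boxtimes\cV''$, with the product filtration, and
$V:=V'\otimes V''$. Its top piece $\gr_kV$ is spanned by
$v_+:=v'_{k_1}\otimes v''_{k_2}$, and $V_0$ is spanned by
$v_-:=v'_0\otimes v''_0$. Let $x,y$ be the coordinates on $U_1\times U_2$ and
$m(x,y):=xy$. By lemma \ref{mellin}a) and the K\"unneth formula,
\begin{equation}\label{kun}
\sigma\mbox{ acts trivially on }H^2(U_1\times U_2,\cV\otimes m^*\cL).
\end{equation}

Let $S_3$ consist of $0$ and all the products $pq$. Put
$U_3:=\mathbb A^1\setminus S_3$ and $U:=m^{-1}(U_3)\subset U_1\times U_2$. The map
$m:U\to U_3$ is the complement in $\mathbb P^1\times U_3$ of the disjoint sections
$x=0,\infty,p,z/q$, where $z$ is the coordinate on $U_3$. So the direct images of
a constant sheaf are geometrically constant, commute with base change, and vanish
in degrees $\geq2$. By induction on the filtration, the sheaves $R^jm_*\cV_i$ are
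lisse, commute with base change, and vanish for $j\geq2$. Put
$$
R:=R^1m_*\cV,\qquad R_i:=\mathrm{Im}(R^1m_*\cV_i\to R).
$$
Then $\gr_iR$ is a lisse quotient of $R^1m_*\gr_i\cV$, so it is geometrically
constant.

\begin{lemma}\label{adm}
The sheaf $R$ is admissible.
\end{lemma}

{\bf Proof}. Take $z\in U_3(F)$. The fibre $m^{-1}(z)$ is the affine line minus a
finite subset of $F$. By lemma \ref{point}, $\sigma$ acts trivially on the stalks
of $\cV'$ and $\cV''$ at all $F$-points. By the same lemma the restriction of $\cV$
to the fibre is admissible. A cocycle on the fundamental group of the fibre with
values in this restriction is an $A$-linear map on $\m$, and it factors through
$\m/\m^{k+2}$. By lemma \ref{drop} it is fixed by $\sigma$. So $\sigma$ acts
trivially on the stalk of $R$ at $z$, and we apply lemma \ref{point} once more.
\hfill$\Box$

{\bf 4. The monodromy of $R$}. Let $\alpha_p,\beta_q,\xi$ and $\gamma_c$
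($c\in S_3$) be the Kummer classes in $H^1(U,\Fl)$ of the functions $x-p$, $y-q$,
$x$ and $xy-c$. The classes $\alpha_p,\beta_q,\xi$ give a basis of the first
cohomology $B$ of a fibre of $m$. Put
$$
\theta_{pq}:=\beta_q+\xi-\alpha_p .
$$
Products of two classes pulled back from the same affine curve vanish. In
particular $\alpha_p\xi=0$, $\gamma_c^2=0$ and $(\gamma_0-\xi)\beta_q=0$. The
identity $pq-xy=q(p-x)+x(q-y)$ gives the Steinberg relation
$(\alpha_p-\gamma_{pq})(\xi+\beta_q-\gamma_{pq})=0$, that is,
$$
\alpha_p\beta_q=\gamma_{pq}\theta_{pq}.
$$
The class of the extension $\cV_i/\cV_{i-2}$ of $\gr_i\cV$ by $\gr_{i-1}\cV$ is
$$
\omega=\sum_pX_p\alpha_p+X_0\xi+\sum_qY_q\beta_q+Y_0(\gamma_0-\xi).
$$
The relations above give
\begin{eqnarray*}
\omega\,\alpha_p&=&-\sum_q\gamma_{pq}\,Y_q\theta_{pq}+\gamma_0\,Y_0\alpha_p,\\
\omega\,\beta_q&=&\sum_p\gamma_{pq}\,X_p\theta_{pq}+\gamma_0\,X_0\beta_q,\\
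\omega\,\xi&=&\gamma_0\Bigl(Y_0\xi-\sum_qY_q\beta_q\Bigr).
\end{eqnarray*}
Define operators $N_c$ on $\gr V\otimes B$ by
$\omega\cdot h=\sum_{c\in S_3}\gamma_c\cdot N_ch$.

Multiplication by $\omega$ is the connecting map
$$
H^1(U,\gr_i\cV)\longrightarrow H^2(U,\gr_{i-1}\cV)=H^1(U_3,R^1m_*\gr_{i-1}\cV).
$$
Since $R^1m_*$ is the top direct image, the edge maps of the Leray spectral
sequence carry it to the connecting map
$H^0(U_3,\gr_iR)\to H^1(U_3,\gr_{i-1}R)$, up to sign. The latter describes the
monodromy of $R_i/R_{i-2}$. Therefore, under the surjection
$\gr V\otimes B\to\gr R$, {\it the operator $N_c$ induces the action of $x_c-1$,
where $x_c\in\pi_{S_3}$, up to a sign independent of $c\in S_3$}. Such signs
multiply all terms of (\ref{inv}) by the same factor, so we ignore them.

Define $\lambda_{pq}:\gr V\otimes B\to\gr V$ by
$$
v\alpha_p\longmapsto-Y_qv,\qquad v\beta_q\longmapsto X_pv,
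$$
and by zero on the other basis elements of $B$. Then
\begin{equation}\label{Nc}
N_ch=\sum_{pq=c}\lambda_{pq}(h)\,\theta_{pq}\qquad(c\neq0).
\end{equation}
Further, $N_0^{n-1}$ sends $v\alpha_p$ to $Y_0^{n-1}v\,\alpha_p$, sends $v\beta_q$
to $X_0^{n-1}v\,\beta_q$, and sends $v\xi$ to
$$
Y_0^{n-1}v\,\xi-\sum_q\ \sum_{i+j=n}X_0^{i-1}Y_qY_0^{j-1}v\,\beta_q ,
$$
where $i,j\geq1$. Hence $\lambda_{p'q'}N_0^{n-1}(v\theta_{pq})$ equals
\begin{equation}\label{step}
\Bigl(\delta_{qq'}X_{p'}X_0^{n-1}+\delta_{pp'}Y_{q'}Y_0^{n-1}
-\sum_{i+j=n}X_{p'}X_0^{i-1}\,Y_{q'}Y_0^{j-1}\Bigr)v .
\end{equation}
The three terms here correspond to the three terms of (\ref{qsh}).

\begin{lemma}\label{nonzero}
The image of $v_-\theta_{11}$ in $R_0$ is not zero.
\end{lemma}

{\bf Proof}. Otherwise the cocycle $v_-\theta_{11}$ on a fibre is the coboundary of
some $u\in V$. Let $\bar u\in\gr_dV$ be the nonzero leading term of $u$. Clearly
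$d\geq1$. On the fibre,
$$
\omega=\sum_pX_p\alpha_p+\sum_qY_q\beta_q+(X_0-Y_0)\xi .
$$
The monomials $\mu_1,\mu_2$ begin with $X_1,Y_1$. So if $d=1$, the coboundary of
$u$ is a combination of $v_-\alpha_1$ and $v_-\beta_1$. This is impossible, since
$\theta_{11}$ involves $\xi$.

If $d\geq2$, then $\omega\bar u=0$. Write
$\bar u=\sum c_i\,v'_i\otimes v''_{d-i}$, where $c_i:=0$ if the basis vector does
not exist. The operator $X_0+\sum X_p-Y_0-\sum Y_q$ kills $\bar u$. This says that
$c_{i+1}=c_i$ whenever $v'_i\otimes v''_{d-1-i}$ exists. In particular all the
coefficients of $\bar u$ are equal. If $d>k_2$, the case $i=d-1-k_2$ shows that
they vanish. If $d\leq k_2$, then $v'_1\otimes v''_{d-1}$ exists, and
$X_1\bar u=0$ gives $c_1=0$. In both cases $\bar u=0$, a contradiction.
\hfill$\Box$

{\bf 5. The end of the proof of theorem \ref{embed}a)}. Put $c:=p_rq_s$. Let
$\varepsilon\in H^1(U_3,\cL)$ be the class with $\varepsilon(e_c)=1$ and
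$\varepsilon(e_{c'})=0$ for the other $c'\in S_3\setminus0$. It extends across
these points $c'$.

The class $\theta_{p_rq_s}$ is the Kummer class of $x(y-q_s)/(x-p_r)$. This
function is a unit on $U_1\times U_2$, and it is constant on the curve $xy=c$.
Hence $m^*\varepsilon\cdot\theta_{p_rq_s}$ has zero residue along each component
of the smooth divisor $(U_1\times U_2)\setminus U$. By the Gysin sequence it
extends to a class in
$$
H^2(U_1\times U_2,m^*\cL)=H^2(U_1\times U_2,\gr_k\cV\otimes m^*\cL).
$$
An affine surface has no $H^3$, so this class lifts to
$H^2(U_1\times U_2,\cV\otimes m^*\cL)$. By (\ref{kun}) the lift is fixed by
$\sigma$. Restricting it to $U$ we get a $\sigma$-invariant class
$$
\Phi\in H^2(U,\cV\otimes m^*\cL)=H^1(U_3,R\otimes\cL)
$$
with $\bar\Phi(e_c)=\pm v_+\theta_{p_rq_s}$ and $\bar\Phi(e_{c'})=0$ for
$c'\neq c$.

By lemma \ref{adm} we may apply (\ref{inv}) to $R$, with $z_0=1$. We obtain in
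$R_0\otimes\bar K$ the relation
$$
\sum\varphi_\sigma(y_{z_1/z_0,d_1}\cdots y_{z_h/z_{h-1},d_h})\,
N_{z_0}N_0^{d_1-1}\cdots N_{z_{h-1}}N_0^{d_h-1}(v_+\theta_{p_rq_s})=0,
$$
where $z_0=1$, $z_h=c$ and $d_1+\dots+d_h=k$.

Expand it by (\ref{Nc}) and (\ref{step}). Each factor $N_{z_{i-1}}N_0^{d_i-1}$
replaces the current pair $(p,q)$ by a pair $(p',q')$ with product $z_{i-1}$. It
does so in one of three ways: it applies a block $X_{p'}X_0^{\bullet}$ and keeps
$q$; or it applies a block $Y_{q'}Y_0^{\bullet}$ and keeps $p$; or it applies one
block of each kind, with the sign $-1$.

A term survives exactly when its $X$-blocks multiply to $\mu_1$ and its $Y$-blocks
multiply to $\mu_2$. These monomials split into blocks in only one way. So the
first member of the pair runs through $p_r,\dots,p_0$, and the second through
$q_s,\dots,q_0$. In the first two cases the letter $y_{z_i/z_{i-1},d_i}$ is the
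corresponding letter of $w_1$ or of $w_2$. In the third case it is
$y_{ab,n+n'}$, where $y_{a,n}$ and $y_{b,n'}$ are the corresponding letters of the
two words.

Thus the surviving terms, with their signs, are the terms of $w_1*w_2$, and the
relation reads
$$
\varphi_\sigma(w_1*w_2)\cdot v_-\theta_{11}=0 .
$$
By lemma \ref{nonzero}, $\varphi_\sigma(w_1*w_2)=0$. \hfill$\Box$

\section{Proof of the freeness theorem}

{\bf 1. Linear relations between the operators $D_\sigma$}. Suppose that $F$
satisfies $(*)$. If $F$ has positive characteristic, let $N$ be the
characteristic. Let $\nu$ be the continuous automorphism of $K$ given by
$1+T\mapsto(1+T)^N$. It has infinite order.

The fixed field of $\nu$ is $\Fl$. Indeed, otherwise it would contain a nonzero
element $u$ of positive valuation, and hence the field $\Fl((u))$. Since $K$ is
finite over $\Fl((u))$, the order of $\nu$ would be finite.

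\begin{lemma}\label{twist}
Let $\sigma_1,\dots,\sigma_n\in H_k$. The space of all $(c_i)\in K^n$ such that
$\sum c_iD_{\sigma_i}=0$ for every $S$ is stable under $\nu$.
\end{lemma}

{\bf Proof}. The space is finite-dimensional, so it is enough to prove that it is
stable under one of $\nu$ and $\nu^{-1}$. We may assume $c_i\in\Lambda$. Fix $S$.

i) $F$ has characteristic $N>0$. Put $S':=\{a^N:a\in S\}$. Let $\iota$ be the
endomorphism of $\mathfrak P$ which raises the coefficients to the $N$-th power.
It commutes with $H$, and $\iota x_\infty=x_\infty^N\iota$. The extension
$F^s/\iota(F^s)$ is purely inseparable, so $M_{S'}=F^s\cdot\iota(M_S)$. Therefore
$\iota$ induces an $H$-equivariant isomorphism $\pi_S\to\pi_{S'}$ which sends
$x_\infty$ to $x_\infty^N$ and identifies the ideals $J$. The induced isomorphism
of the modules $\gr J$ is $\nu$-semilinear and commutes with the $D_{\sigma_i}$.
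So the relation for $S'$ implies $\sum\nu^{-1}(c_i)D_{\sigma_i}=0$ for $S$.

ii) $F$ has characteristic zero. Let $S'$ be the preimage of $S$ under
$t\mapsto t^N$. By $(*)$ it is contained in $F$. The endomorphism
$t^{-1/\ell^j}\mapsto t^{-N/\ell^j}$ of $\mathfrak P$ commutes with $H$ and maps
$M_S$ into $M_{S'}$. It induces an $H$-equivariant homomorphism
$\pi_{S'}\to\pi_S$ sending $x_\infty$ to $x_\infty^N$. On the abelianizations it
sends $x_0$ to $x_0^N$, and $x_a$ to $x_{a^N}$ for $a\neq0$. As $N$ is prime to
$\ell$, the homomorphism is surjective and maps $J$ onto $J$. The induced
surjection of the modules $\gr J$ is $\nu$-semilinear and commutes with the
$D_{\sigma_i}$. So the relation for $S'$ implies $\sum\nu(c_i)D_{\sigma_i}=0$ for
$S$. \hfill$\Box$

{\bf 2. Proof of theorem \ref{embed}b)}. We use Artin's argument. Suppose that
$\sigma_1,\dots,\sigma_n$ are linearly independent in $P_k/P_{k+1}$, and that
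$\sum c_iD_{\sigma_i}=0$ is a nontrivial relation over $K$. Choose it with the
least possible number of nonzero coefficients, one of them equal to $1$. By lemma
\ref{twist}, $(\nu(c_i)-c_i)$ is a shorter relation, so it is zero. Then all $c_i$
lie in $\Fl$, which contradicts the independence of the $\sigma_i$.

So the $D_{\sigma_i}$ are linearly independent over $K$. They remain independent
after extension of scalars to $\bar K$. By (\ref{expand}) the same is true of the
$\varphi_{\sigma_i}$. \hfill$\Box$

{\bf 3. Enveloping algebras}. We use two results of Milnor and Moore [MM, \S\S4, 6]
on connected graded Hopf algebras over a field. (Double all degrees to match
their sign conventions.)

i) If $C\to C'$ is a surjection of such Hopf algebras, then $C$ is cofree as a
left or right $C'$-comodule.

ii) The primitive elements of the restricted enveloping algebra $u(\mathfrak q)$ of
a positively graded restrestricted Lie algebra $\mathfrak q$ are exactly the elements of $\mathfrak q$.

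\begin{proposition}\label{env}
Let $\mathfrak q\subset\mathfrak p$ be a graded restricted subalgebra whose
components are finite. Then $u(\mathfrak q)$ is a free associative algebra, and
the map $u(\mathfrak q)\to\prod_S\mathrm{End}(\gr J)$ is injective.
\end{proposition}

{\bf Proof}. Let $C'$ be the graded dual of $u(\mathfrak q)\otimes\bar K$. The
homomorphism of algebras $u(\mathfrak q)\otimes\bar K\to\cC^\vee$ is dual to a
homomorphism of coalgebras $\rho:\cC\to C'$.

Theorem \ref{embed}a) says that the generators $\varphi_\sigma$ are primitive. So
$\rho$ is a homomorphism of Hopf algebras. By ii), the dual of the space of
indecomposables of $C'$ is $\mathfrak q\otimes\bar K$. Hence theorem \ref{embed}b)
says that $\rho$ is surjective on indecomposables. Therefore $\rho$ is surjective.
This proves the second assertion.

Let $\mathcal Y$ be the span of the letters. Splitting off the last letter of a
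word gives an exact sequence of left $\cC$-comodules
$$
0\longrightarrow\bar K\longrightarrow\cC\longrightarrow\cC\otimes\mathcal Y
\longrightarrow0 .
$$
By i) it is a resolution of $\bar K$ by cofree $C'$-comodules. Hence
$\mathrm{Ext}^2_{u(\mathfrak q)}(\Fl,\Fl)=0$. This group is dual to the space of
relations in a minimal presentation of the connected graded algebra
$u(\mathfrak q)$. So there are no relations. \hfill$\Box$

{\bf 4. Proof of theorem \ref{graded}}. a) The algebra $\mathfrak p$ is the
filtered union of its finitely generated graded restricted subalgebras, and each
of these has finite components. Since $\mathrm{Tor}$ commutes with filtered
unions, proposition \ref{env} gives
$\mathrm{Tor}_2^{u(\mathfrak p)}(\Fl,\Fl)=0$. So $u(\mathfrak p)$ is the free
associative algebra on a minimal system of homogeneous generators of
$\mathfrak p$. Taking primitive elements, we see that $\mathfrak p$ is the free
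restricted Lie algebra on these generators.

b) Put $Q_k:=Q\cap P_k$ and $\mathfrak q:=\bigoplus Q_k/Q_{k+1}$. Choose a minimal
system of homogeneous generators of $\mathfrak q$ and lift it to elements
$\sigma_i\in Q_{k_i}$. There are finitely many of each degree, so they converge
to $1$. They generate every quotient $Q/Q_k$, and hence generate $Q$
topologically.

Let $G$ be the free pro-$\ell$ group on symbols $g_i$ converging to $1$, and let
$G\to Q$ be the surjection $g_i\mapsto\sigma_i$. The ring $\Fl[[G]]$ consists of
the noncommutative power series in the variables $g_i-1$. Give $g_i-1$ the degree
$k_i$.

Let $g\in G$, $g\neq1$. The leading term of $g-1$ is a nonzero homogeneous
noncommutative polynomial $h$ in these variables, of some degree $k$. Then $g-1$
maps $J$ into $\m^kJ$, and the induced operator on $\gr J$ is $h(D_{\sigma_i})$.
By proposition \ref{env} this operator is nonzero for some $S$. So $g$ has
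nontrivial image in $Q$, and $G\to Q$ is an isomorphism. \hfill$\Box$

{\bf 5. Proof of theorem \ref{main}}. Let $Q\subset P(F)$ be a finitely generated
closed subgroup. Each group $Q/(Q\cap P_k)$ is a finitely generated nilpotent
pro-$\ell$ group of finite exponent, so it is finite. By theorem \ref{graded}b),
$Q$ is free. \hfill$\Box$

\vskip 3mm\noindent
{\bf REFERENCES}
\begin{itemize}
\item[{[AI]}] Anderson G., Ihara Y.: {\it Pro-$l$ branched coverings of $\mathbb P^1$
and higher circular $l$-units}. Ann. of Math. 128 (1988), 271--293.
\item[{[Bo]}] Bogomolov F.A.: {\it On the structure of Galois groups of the fields of
rational functions}. Proc. Symp. Pure Math., vol. 58, part 2 (1995).
\item[{[CGRR]}] Charlton S., Gangl H., Radchenko D., Rudenko D.: {\it On the Goncharov
depth conjecture and polylogarithms of depth two}. arXiv:2210.11938.
\item[{[DT]}] Deligne P., Terasoma T.: {\it Harmonic shuffle relation for associators}.
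Preprint, 2005.
\item[{[GL]}] Gabber O., Loeser F.: {\it Faisceaux pervers $\ell$-adiques sur un tore}.
Duke Math. J. 83 (1996), 501--606.
\item[{[G1]}] Goncharov A.B.: {\it Geometry of configurations, polylogarithms, and
motivic cohomology}. Adv. Math. 114 (1995), 197--318.
\item[{[G2]}] Goncharov A.B.: {\it Polylogarithms and motivic Galois groups}.
Proc. Symp. Pure Math., vol. 55, part 2 (1994), 43--96.
\item[{[G3]}] Goncharov A.B.: {\it Deninger's conjecture on $L$-functions of elliptic
curves at $s=3$}. arXiv:alg-geom/9512016.
\item[{[Ho]}] Hoffman M.E.: {\it Quasi-shuffle products}. J. Algebraic Combin. 11
(2000), 49--68.
\item[{[M]}] Markarian N.: {\it Multiplicative convolution and double shuffle
relations}. arXiv:2604.26357.
\item[{[MM]}] Milnor J., Moore J.: {\it On the structure of Hopf algebras}.
Ann. of Math. 81 (1965), 211--264.
\item[{[Po]}] Positselski L.: {\it Koszul property and Bogomolov's conjecture}.
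Int. Math. Res. Not. 2005, no. 31, 1901--1936.
\item[{[Ps]}] Pstr\k{a}gowski P.: {\it The Elementary Type Conjecture is true}.
arXiv:2612.34634.
\item[{[R]}] Rudenko D.: {\it On the Goncharov depth conjecture and a formula for
volumes of orthoschemes}. arXiv:2012.05599.
\item[{[W]}] Wojtkowiak Z.: {\it On $l$-adic iterated integrals, III. Galois actions on
fundamental groups}. Nagoya Math. J. 178 (2005), 1--36.
\end{itemize}

\end{document}
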